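\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\eps{\varepsilon}
\def\dif{{\mathrm d}}
\def\e{{\mathrm e}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\mT{{\mathbb T}}
\def\mP{{\mathbb P}}
\def\mE{{\mathbb E}}
\def\cN{{\mathcal N}}
\def\cB{{\mathcal B}}
\def\cP{{\mathcal P}}
\def\sB{{\mathscr B}}
\def\bF{{\mathbf F}}
\def\fm{{\mathfrak m}}
\def\dur{{\mathsf t}}
\def\TV{{\mathrm{TV}}}
\def\<{\langle}
\def\>{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Strong Feller property for degenerate L\'evy noises]{Strong Feller property for parabolic equations driven by degenerate L\'evy noises}
\author{Claude}
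\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander type theorem for the strong Feller property in infinite dimensions. It concerns parabolic systems on a torus with polynomial nonlinearity, forced on finitely many Fourier modes by a L\'evy process which may be purely discontinuous. Suppose that brackets of length $N^a$, $a<2$, reach all frequencies up to $N$, and that the intensity of small jumps exceeds a fixed power of the logarithm. Then the transition probabilities are continuous in total variation. Below a smaller power of the logarithm this fails. As an application, the 2D Navier--Stokes equation forced on four modes by a symmetric $\alpha$-stable process is exponentially mixing in total variation, for every viscosity and every $\alpha\in(0,2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mT^d=\mR^d/2\pi\mZ^d$ and $s>d/2$. Let $H$ be a closed, translation invariant subspace of $H^s(\mT^d;\mR^l)$, with norm $\|\cdot\|$ and scalar product $\<\cdot,\cdot\>$. We study the equation
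\begin{equation}\label{SDE}
\dif X_t=F(X_t)\dif t+\dif L_t,\quad X_0=x\in H,\qquad F(x)=\kappa\Delta x+\cN(x),
\end{equation}
where $\kappa>0$ and $\cN(x)=\sum_{j=1}^D\cN_j(x,\dots,x)$ with $D\geq2$. Each $\cN_j$ is symmetric and $j$-linear, maps trigonometric polynomials of $H$ into $H$, and loses at most one derivative:
\begin{equation}\label{Fourier}
\big|\widehat{\cN_j(x_1,\dots,x_j)}(k)\big|\leq C(1+|k|)\sum_{k_1+\dots+k_j=k}|\hat x_1(k_1)|\cdots|\hat x_j(k_j)|.
\end{equation}
The noise $L$ is a L\'evy process with L\'evy measure $\nu$, taking values in a \emph{finite dimensional} space $E\subset H$ of trigonometric polynomials. Its drift and Gaussian part are arbitrary and may vanish. On $E$ we write $|z|=\|z\|$. A solution which explodes is sent to an isolated cemetery point. We denote the transition probabilities by $\cP_t(x,\cdot)$, and set $\|\mu\|_\TV=\sup_\Gamma|\mu(\Gamma)|$.

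Let $\Pi_N$ be the projection onto the space $H_N$ of elements of $H$ with frequencies $|k|\leq N$. Let $\sB_0$ be the unit ball of $E$, and
$$
\sB_{j+1}:=\{\cN_D(g,e_1,\dots,e_{D-1}):\ g\in\sB_j,\ e_1,\dots,e_{D-1}\in\sB_0\}.
$$
Up to a factor, these vectors are the constant Lie brackets $[\cdots[[F,g],e_1],\dots,e_{D-1}]$. We use a quantitative H\"ormander condition and a lower bound on the small jumps.

\begin{enumerate}
\item[{\bf (H$^a$)}] For all large $N$, every unit vector of $H_N$ is a finite sum $\sum_ic_ig_i$ with $g_i\in\bigcup_{j\leq N^a}\sB_j$ and $\sum_i|c_i|\leq\exp(N^a)$.
\item[{\bf (J$^\beta$)}] There are $c,r_0\in(0,1)$ and a probability measure $\chi$ on the unit sphere of $E$, not carried by a proper subspace, such that for all Borel sets $\Gamma$,
$$
\nu(\Gamma)\geq c\int\!\!\int_0^{r_0}1_\Gamma(r\theta)\Big(\log\frac1r\Big)^\beta\frac{\dif r}{r}\,\chi(\dif\theta).
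$$
\end{enumerate}
Condition {\bf (J$^\beta$)} holds for every $\beta$ if $L$ is a nondegenerate $\alpha$-stable process, $0<\alpha<2$, with any spectral measure. It also holds for tempered and truncated stable processes, and for the L\'evy measures of \cite{SZ} in dimension at least two. It is preserved when an arbitrary independent L\'evy process is added.

The main result is the following.

\begin{theorem}\label{Main1}
Let $1\leq a<2$. Assume {\bf (H$^a$)} and {\bf (J$^\beta$)} with $\beta=8(2d+51)/(2-a)$. For any $R,t>0$ there is $C>0$ such that for all distinct $x,x'$ with $\|x\|,\|x'\|\leq R$,
\begin{equation}\label{TVest}
\|\cP_t(x,\cdot)-\cP_t(x',\cdot)\|_\TV\leq C\Big(\log\big(2+\|x-x'\|^{-1}\big)\Big)^{-(2-a)/32}.
\end{equation}
In particular, $\cP_t$ is strong Feller for every $t>0$.
\end{theorem}

A lower bound of logarithmic type on the jump intensity cannot be avoided.

\begin{theorem}\label{Main2}
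Assume that $\dim H_N\geq cN^d$ for large $N$, that $L$ has no Gaussian part, and that
\begin{equation}\label{Few}
\nu(|z|>\eps)\leq C(\log(1/\eps))^{d/2},\qquad 0<\eps\leq1/2.
\end{equation}
Then, for all sufficiently small $t>0$, $\cP_t$ is not strong Feller.
\end{theorem}

\begin{remark}\rm
For $d=2$, Theorem \ref{Main2} applies to variance gamma noise. For $d\geq3$, (\ref{Few}) is compatible with the Hartman--Wintner condition \cite{HW}. Thus $L_t$ may have a smooth density for all $t>0$ while the strong Feller property fails. We do not determine the critical power of the logarithm, and the value of $\beta$ in Theorem \ref{Main1} is far from optimal. Purely atomic L\'evy measures are not covered by Theorem \ref{Main1}.
\end{remark}

\begin{example}\label{Ex}\rm
The following systems satisfy {\bf (H$^a$)} for every $a>1$; see Lemma \ref{LeNS}.

(i) \emph{Navier--Stokes, $d\geq2$.} Here $H$ consists of the divergence free fields with zero mean, and $\cN(x)=-P\,\mathrm{div}(x\otimes x)$, where $P$ is the Leray projection. The space $E$ consists of the elements of $H$ with frequencies in $Z$. The set $Z\subset\mZ^d\setminus\{0\}$ is finite and symmetric, generates $\mZ^d$, and contains two vectors of different lengths. For $d=2$ one can take $Z=\{\pm(1,0),\pm(1,1)\}$, and then $\dim E=4$.

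(ii) \emph{Allen--Cahn, $d\geq1$.} Here $H=H^s(\mT^d)$, $\cN(x)=x-x^3$ and $E=H_1$.
\end{example}

Since Theorem \ref{Main1} needs no moments, it gives ergodicity for very heavy tails. We write $|x|_0$ for the $L^2$-norm.

\begin{theorem}\label{Main3}
In Example \ref{Ex}(i), let $d=2$ and let $\kappa>0$ be arbitrary. Assume {\bf (J$^\beta$)} with some $\beta>440$, and with $\chi$ not carried by a closed half-space whose boundary contains $0$.
\begin{enumerate}[\rm(i)]
\item If $\int_{|z|>1}\log|z|\,\nu(\dif z)<\infty$, there is a unique invariant probability measure $\mu$, and $\|\cP_t(x,\cdot)-\mu\|_\TV\to0$ for every $x\in H$.
\item If $\int_{|z|>1}|z|^p\nu(\dif z)<\infty$ for some $p\in(0,1]$, then for some $c,C>0$,
$$
\|\cP_t(x,\cdot)-\mu\|_\TV\leq C\e^{-ct}(1+|x|_0^p),\qquad x\in H,\ t\geq0.
$$
\end{enumerate}
\end{theorem}

In finite dimensions, Song and Zhang \cite{SZ} proved the strong Feller property for additive degenerate L\'evy noise under a rank condition on brackets, using Bismut's variation of jump sizes \cite{Bi}. Smooth densities under H\"ormander conditions were obtained later in \cite{Zh,HPZ}. Theorem \ref{Main1} is an infinite dimensional counterpart of the strong Feller statement in \cite[Theorem 1.1]{SZ}.

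For nonlinear parabolic equations, the strong Feller property is classical when all modes, or all but finitely many, are forced \cite{FM,EH}. Hairer and Mattingly \cite[Section 3]{HM} pointed out that no H\"ormander criterion for it was available in infinite dimensions. They introduced the asymptotic strong Feller property instead, and used it to prove unique ergodicity of the 2D Navier--Stokes equation with Brownian forcing on four modes; see also \cite{MP,HM2}. Bounded degenerate noise was treated in \cite{KNS}. Quantitative observation estimates for the adjoint equation were recently used in \cite{LLL} for the primitive equations. The mixing rates in these works are in Wasserstein or dual-Lipschitz distances.

For jump noise, the closest result is due to Peng, Zhai and Zhang \cite{PZZ}. They prove the e-property and uniqueness of the invariant measure for the 2D Navier--Stokes equation driven by a degenerate subordinated Brownian motion, assuming an exponential moment of the subordinator. That assumption excludes stable noise, for which existence of invariant measures was studied in \cite{DXZ}. Their class contains variance gamma noise, so by Theorem \ref{Main2} their hypotheses do not imply the strong Feller property.

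The difficulty in Theorem \ref{Main1} is that two solutions must be made to meet exactly, in finite time, using finitely many directions. We follow the scheme of Lebeau and Robbiano \cite{LR}: frequencies up to $N$ are controlled, dissipation gains $\exp(-cN^2T)$ on the others, and the step is repeated on shorter and shorter time intervals. This requires a control cost $\exp(N^{2-\epsilon})$, which iterating a Norris type lemma does not provide. We obtain it in three steps.
\begin{itemize}
\item For a fixed initial covector, the observation of the Galerkin adjoint equation is holomorphic in the sizes of certain very small jumps. We extrapolate these sizes to order one, where they can imitate any control.
\item A comparison lemma, with errors relative to the largest possible observation, shows that the rest of the noise does not spoil this imitation.
\item The covectors form a space of polynomial dimension. Hence a net argument, as used for random matrices \cite{RV}, makes the bound uniform and removes the problem of anticipation.
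\end{itemize}
Coupling through an approximate right inverse of the linearisation is taken from \cite{HM,KNS}.

Section 2 collects deterministic estimates. Section 3 contains the lower bound for the Galerkin system. Theorems \ref{Main1}, \ref{Main2} and \ref{Main3} are proved in Sections 4, 5 and 6.

Convention: positive constants $c,C$ may change from line to line. They may depend on the equation, on the noise and on a radius $R$, but never on $N$.

\section{Deterministic estimates}

\subsection{Local solutions and linearisation}
Write $\|x\|_\pm$ for the $H^{s\pm1}$-norms, so that $\|x\|_+^2=\|x\|^2+\|\nabla x\|^2$. Set $\|x\|_{(\sigma)}:=\|\e^{\sigma|\nabla|}x\|$. Since $s>d/2$, (\ref{Fourier}) gives, uniformly in $\sigma\geq0$,
\begin{equation}\label{Alg}
\begin{split}
\|\e^{\sigma|\nabla|}\cN_j(x_1,\dots,x_j)\|_-&\leq C\prod_i\|x_i\|_{(\sigma)},\\
\|\cN_j(x_1,\dots,x_j)\|&\leq C\sum_i\|x_i\|_+\prod_{i'\neq i}\|x_{i'}\|.
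\end{split}
\end{equation}
Let $\cB_t:H\to H^{s-1}$ be uniformly bounded operators. For $T\leq1$, the energy estimate for $\dot\xi=\kappa\Delta\xi+\cB_t\xi+g$ reads
\begin{equation}\label{Lin}
\sup_{[0,T]}\|\xi\|^2+\int_0^T\|\xi\|_+^2\leq C\Big(\|\xi_0\|^2+\int_0^T\|g\|_-^2\Big).
\end{equation}
In particular, the propagators are bounded on $H$ and are Lipschitz functions of $\cB$. We shall use this with $\cB=D\cN(X)$, and with
\begin{equation}\label{Mean}
\cB=\int_0^1D\cN(X+\zeta(X'-X))\dif\zeta,
\end{equation}
which governs the difference of two solutions.

For a c\`adl\`ag $E$-valued path $\ell$ with $\ell_0=0$, the solution with forcing path $\ell$ is $X(x,\ell)=v+\ell$, where $\dot v=F(v+\ell)$ and $v_0=x$.

\begin{lemma}\label{LeLoc}
For each $R$ there is $t_R\in(0,1]$ with the following property. Let $T\leq t_R$, $\|x\|,\|x'\|\leq R$ and $|\ell|,|\ell'|\leq1$ on $[0,T]$. Then $X=X(x,\ell)$ and $X'=X(x',\ell')$ exist on $[0,T]$, and for $t\leq T$,
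\begin{gather}
\|X_t\|_{(t)}^2+\int_0^T\|X\|_+^2\leq C,\qquad \|X_t\|\leq\|x\|+C\sqrt t+|\ell_t|,\label{Gev}\\
\|X_t-X'_t\|\leq C\big(\|x-x'\|+\|\ell-\ell'\|_{L^2(0,T)}\big)+|\ell_t-\ell'_t|.\label{Lip}
\end{gather}
\end{lemma}

\begin{proof}
We use the method of Foias and Temam \cite{FT}. By (\ref{Alg}) and Young's inequality, the Galerkin approximations of $v$ satisfy
$$
\frac{\dif}{\dif t}\|v_t\|_{(t)}^2+\kappa\|\nabla v_t\|_{(t)}^2\leq C(1+\|v_t\|_{(t)})^{2D}.
$$
The same inequality holds without the weight. This gives local existence and (\ref{Gev}). Uniqueness and (\ref{Lip}) follow by applying (\ref{Lin}) to $v'-v$, with $\cB$ as in (\ref{Mean}) and $g=(\kappa\Delta+\cB)(\ell'-\ell)$.
\end{proof}

\subsection{Two inequalities for holomorphic functions}

\begin{lemma}\label{LeHol}
Let $f$ be holomorphic on $\{\zeta\in\mathbb C^j:\max_i|\zeta_i|<10\}$, with $|f|\leq3$.
\begin{enumerate}[\rm(i)]
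\item Suppose $|f|\leq M$ on $[0,1]^j$, where $M\geq\e^{-n}$ for an integer $n\geq j$. Then
$$|\partial_1\cdots\partial_jf(0)|\leq C(2n^2)^jM.$$
If $j=1$, then also $|f'|\leq Cn^2M$ and $|f''|\leq Cn^4M$ on $[0,1]$.
\item If $j=1$ and $S\subset[0,1]$ has measure at least $\mu>0$, then for every integer $k\geq1$,
$$
\sup_{[0,1]}|f|\leq(2\e/\mu)^k\sup_S|f|+8^{-k}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Taylor polynomial of total degree $n$ differs from $f$ by at most $C5^{-n}\leq CM$ on the polydisc of radius $2$. Apply Markov's inequality $\sup_{[0,1]}|P'|\leq2n^2\sup_{[0,1]}|P|$ to this polynomial in each variable. For the last assertion, bound the derivatives of the remainder by Cauchy's inequality.

(ii) Choose $\zeta_0,\dots,\zeta_k$ in the closure of $S$ with $|\zeta_i-\zeta_{i'}|\geq|i-i'|\mu/k$. On $[0,1]$, the Lagrange polynomial with these nodes is at most $\frac{(2k/\mu)^k}{k!}\sup_S|f|$ in modulus. Hermite's formula on the circle $|\zeta|=9$ bounds the interpolation error by $8^{-k}$.
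\end{proof}

\subsection{The bracket condition in the examples}
The algebra below is a quantitative form of the computations in \cite{HM,Ro}.

\begin{lemma}\label{LeNS}
The systems of Example \ref{Ex} satisfy {\bf (H$^a$)} for every $a>1$.
\end{lemma}

\begin{proof}
Let $e_k$ be the complex exponential of frequency $k$. We may use complex combinations, since separating real and imaginary parts costs a constant factor per bracket. In case (ii), $\cN_3(g,e,1)=-ge$, so $e_k$ is reached in $C|k|$ steps with constant loss per step.

In case (i), call $k\to k+j$ a \emph{move} if $j\in Z$, the vectors $k,j$ are linearly independent, and $|k|\neq|j|$. For $\mathbf a\perp k$ and $\mathbf b\perp j$,
$$
-2\cN_2(\mathbf ae_k,\mathbf be_j)=\mathrm i\,P\big\{[(\mathbf a\cdot j)\mathbf b+(\mathbf b\cdot k)\mathbf a]e_{k+j}\big\}.
$$
Denote by $\perp$ the rotation by a right angle in the plane of $k,j$. Put $A=k^\perp\cdot j$, so that $|A|\geq1$, and take $\mathbf b=j^\perp$. If $\mathbf a$ is normal to this plane, the right side is $-\mathrm iA\mathbf ae_{k+j}$. If $\mathbf a=k^\perp$, it is
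$$
\mathrm iA\,(|j|^2-|k|^2)\,|k+j|^{-2}(k+j)^\perp e_{k+j}.
$$
Thus a move produces all polarisations at $k+j$ from those at $k$, with a loss polynomial in $|k|$. It remains to show that each $k\neq0$ is reached from $Z$ in at most $C|k|$ moves. The total loss on $H_N$ is then at most $\exp(CN\log N)$.

There are independent $k_0,j_0\in Z$ with $|k_0|>|j_0|$, since otherwise all elements of $Z$ would have the same length. We may assume $k_0\cdot j_0\geq0$. Repeatedly adding $j_0$ then leads by moves to arbitrarily large vectors.

Let $|k|$ be large and $j\in Z$. Either $k\to k+j$ is a move, or $k$ is parallel to $j$. In the latter case $k\to k+j'\to k+j'+j\to k+j$ consists of moves, for any $j'\in Z$ not parallel to $j$. Since $Z$ generates $\mZ^d$, outside a fixed cube each coordinate step takes a bounded number of moves. As $d\geq2$, this proves the claim outside that cube.

Finally, for $k\neq0$ in the cube, choose $j\in Z$ independent of $k$ with $k\cdot j\geq0$. Then $k+ij\to k+(i-1)j$ is a move for each $i\geq1$, so $k$ is reached as well.
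\end{proof}

\section{Observation of the Galerkin system}

In this section and the next, the hypotheses of Theorem \ref{Main1} are in force. Put $b=(2-a)/8$. For a large real parameter $N$, define
\begin{equation}\label{Par}
\begin{gathered}
T=N^{-b},\quad K=N^2,\quad h=N^{-5},\quad h_0=N^{-2d-17},\\
\lambda=N^{2d+50},\quad n=\lceil N^{2-7b}\rceil,\\
\eps=\exp(-N^b),\quad \omega=\exp(-N^{2-5b}),\quad \delta=\exp(-N^{2-4b}).
\end{gathered}
\end{equation}
All statements below hold for $N$ sufficiently large.

Since $b\beta=2d+51$, condition {\bf (J$^\beta$)} shows that $\nu$ dominates $\lambda$ times the law of $r\theta$, where $r$ is uniform on $[\eps,2\eps]$ and $\theta$ is independent with law $\chi$. We can therefore realise the noise as
\begin{equation}\label{Dec}
L_t=L'_t+\sum_{\tau_i\leq t}r_i\theta_i.
\end{equation}
Here $(\tau_i)$ is a Poisson process of rate $\lambda$, the pairs $(r_i,\theta_i)$ are copies of $(r,\theta)$, and $L'$ is a L\'evy process, all independent. We call the $\tau_i$ the \emph{selected} jump times. Removing the jumps larger than $1$ and using Doob's inequality, we also have
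\begin{equation}\label{Doob}
\mP\Big(\sup_{[0,t]}|L|>y\Big)\leq Ct/y^2,\qquad t,y\in(0,1].
\end{equation}

\subsection{Controls}
Let $F_K$ be the restriction of $\Pi_KF$ to $H_K$. For $z\in E$, define a vector field on $H_K\times H_K$ by
$$
\bF_z(v,q):=\big(F_K(v+z),\,-DF_K(v+z)^*q\big).
$$
It is a polynomial of degree at most $D$ in $z$. Fix $R_1$ and an initial point $(v_0,q_0)$ such that
\begin{equation}\label{Init}
\|v_0\|\leq R_1,\qquad\|q_0\|\leq2,\qquad\|\Pi_Nq_0\|\geq1/4.
\end{equation}
The estimates of this section are uniform over such points.

A \emph{control} is a measurable map $u$ from an interval $[0,\dur(u)]$, $\dur(u)\leq h_0$, into the unit ball of $E$. Concatenation is denoted by $*$. Solve $(\dot v,\dot q)=\bF_{u(t)}(v,q)$ from $(v_0,q_0)$, and set
$$
\Phi(u):=\Pi_Eq_{\dur(u)},\qquad M(t):=\sup_{\dur(u)\leq t}|\Phi(u)|,
$$
where $\Pi_E$ is the orthogonal projection onto $E$.

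For complex $z$ with $|z|\leq21$, the field $\bF_z$ is bounded by $CK^2$ on bounded subsets of the complexified space. Moreover $K^2h_0\to0$. We may therefore use complex $u$ with $|u|\leq21$, and multiply the field by complex speeds whose moduli have total integral at most $10h_0$. The solution then exists, depends holomorphically on these parameters, and satisfies $\|q\|\leq3$. This justifies all applications of Lemma \ref{LeHol} below.

\begin{lemma}\label{LeLow}
We have $M(h_0/2)\geq\e^{-n}$.
\end{lemma}

\begin{proof}
Set $M'=\max(M(h_0/2),\e^{-n})$ and $\Phi_g(v,q)=\<q,g\>$. Let $g\in\sB_0$, $1\leq j\leq N^a$ and $z_1,\dots,z_j\in\sB_0$. Consider the control which takes the values $z_1,\dots,z_j$ in turn, for durations $\zeta_ih_0/(2j)$. By Lemma \ref{LeHol}(i),
\begin{equation}\label{Words}
|\bF_{z_1}\cdots\bF_{z_j}\Phi_g(v_0,q_0)|\leq C(4jn^2/h_0)^jM'\leq\exp(CN^a\log N)M'.
\end{equation}
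For any $g\in H_K$ we have $\bF_z\Phi_g=-\<q,DF(v+z)g\>$. Take the $(D-1)$-fold difference in $z$ at $0$, with increments $e_1/D,\dots,e_{D-1}/D$, where $e_i\in\sB_0$. This gives a signed sum $\mathbf G$ of $2^{D-1}$ fields $\bF_z$, $|z|\leq1$, such that
$$
\mathbf G\Phi_g=-D!\,D^{1-D}\,\Phi_{\cN_D(g,e_1,\dots,e_{D-1})}.
$$
By (\ref{Fourier}), $\sB_j\subset H_K$ for $j\leq N^a$, so this identity can be iterated. With (\ref{Words}), it gives $|\<q_0,g\>|\leq\exp(CN^a\log N)M'$ for all $g\in\bigcup_{j\leq N^a}\sB_j$. Now {\bf (H$^a$)} and (\ref{Init}) yield
$$
1/4\leq\exp(CN^a\log N)M'.
$$
Since $n\geq N^{a+b}$, this forces $M'>\e^{-n}$.
\end{proof}

\subsection{A comparison lemma}
Let $\bar h=h_0/(4n)$. Divide $[h_0/2,h_0]$ into $2n$ steps of length $\bar h$. Since $M(h_0)\leq3<4^n\e^{-n}$, Lemma \ref{LeLow} gives $t_*\in[h_0/2,h_0-\bar h]$ such that
\begin{equation}\label{Doub}
M(t_*+\bar h)\leq2M,\qquad M:=M(t_*)\geq\e^{-n}.
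\end{equation}
Let $\fm(z)=(1,z,z^{\otimes2},\dots,z^{\otimes D})$ and $\fm(u)=\int_0^{\dur(u)}\fm(u(t))\dif t$. These vectors lie in a fixed finite dimensional space, spanned by the $\fm(z)$ with $|z|\leq1$.

The next lemma is a form of the chattering principle of control theory. Its point is that the error is proportional to $M$, although $M$ may be exponentially small.

\begin{lemma}\label{LeCom}
Let $u_i,u_i'$, $1\leq i\leq J$, be possibly empty controls of duration at most $\bar h/2$. Suppose $\sum_i\max(\dur(u_i),\dur(u_i'))\leq t_*+\bar h/2$. Then
\begin{align*}
&|\Phi(u_1*\cdots*u_J)-\Phi(u_1'*\cdots*u_J')|\\
&\qquad\leq CM\sum_i\Big(\frac{n^3}{h_0}|\fm(u_i)-\fm(u_i')|+\frac{n^6}{h_0^2}\big(\dur(u_i)^2+\dur(u_i')^2\big)\Big).
\end{align*}
\end{lemma}

\begin{proof}
Fix controls $u^-,u^+$ of total duration at most $t_*+\bar h/2$. For a nonempty control $u$, let $u^\zeta$ be $u$ linearly reparametrised to have duration $\zeta\bar h/2$. The function $f(\zeta)=\Phi(u^-*u^\zeta*u^+)$ extends holomorphically to $|\zeta|<10$. By (\ref{Doub}), $|f|\leq2M$ on $[0,1]$. Lemma \ref{LeHol}(i), applied to the components of $f$, gives
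$$
|f'|\leq Cn^2M,\qquad|f''|\leq Cn^4M\qquad\text{on }[0,1].
$$
The derivative $f'(0)$ is the differential of the endpoint map of $u^+$, applied to $\frac{\bar h}{2\dur(u)}\int\bF_{u(t)}\dif t$ evaluated at the endpoint of $u^-$. Since $\bF_z$ is a linear function of $\fm(z)$, we have
$$
f'(0)=\frac{\bar h}{2\dur(u)}\Psi\fm(u)
$$
for a linear map $\Psi$ depending only on $u^\pm$. Taking constant controls $u$ shows that $\|\Psi\|\leq Cn^2M/\bar h$. If $\dur(u)\leq\bar h/2$, Taylor's formula at $\zeta=2\dur(u)/\bar h$ gives
$$
|\Phi(u^-*u*u^+)-\Phi(u^-*u^+)-\Psi\fm(u)|\leq Cn^4M\,\dur(u)^2/\bar h^2.
$$
Replace the $u_i$ by the $u_i'$ one at a time and sum these estimates.
\end{proof}

\subsection{A lower bound for the random observation}

\begin{proposition}\label{PrSub}
Assume (\ref{Init}). With probability at least $1/4$, the path $L|_{[0,h_0]}$ is a control and the corresponding solution satisfies
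$$
\max_{\tau_i\leq h_0}|\<q_{\tau_i},\theta_i\>|\geq3\omega.
$$
\end{proposition}

\begin{proof}
Put $\eta=n^{-4}$, $h_1=h_0n^{-7}$ and $h_2=h_0n^{-16}$. Partition $[0,h_0]$ into \emph{cells} of length $h_1$ and into \emph{small cells} of length $h_2$. Let $m$ be the number of selected jumps in $[0,h_0]$.

\smallskip
(1) Choose disjoint sets $U_1,\dots,U_{\dim E}$ of positive $\chi$-measure such that any selection of one vector from each is a basis of $E$, with uniformly bounded dual basis. Consider the following conditions:
\begin{itemize}
\item $m\leq\lambda$, and $|L'|\leq\eta/2$ on $[0,h_0]$;
\item each small cell contains, for every $k$, a selected jump with $\theta_i\in U_k$.
\end{itemize}
We have $n\leq N^2$, so $h_0/\eta^2\to0$ and $\lambda h_2\geq N$. Also $\lambda\eps/\eta\to0$. By (\ref{Doob}) and (\ref{Dec}), these conditions hold with probability tending to one.

Fix $L'$, $(\tau_i)$ and $(\theta_i)$ satisfying them. For $r\in\mathbb C^m$, write
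$$u^r(t)=L'_t+\sum_{\tau_i\leq t}r_i\theta_i.$$
The actual vector $r$ is uniform on $Q=[\eps,2\eps]^m$, and $u^r$ is a control for each $r\in Q$. It suffices to prove the desired inequality on half of $Q$.

\smallskip
(2) We first find a good $r^*\in\mR^m$, which need not lie in $Q$. Choose a control $u^*$ with $\dur(u^*)\leq t_*$ and $|\Phi(u^*)|\geq M/2$. Let $J=\lfloor\dur(u^*)/h_1\rfloor$.

By Carath\'eodory's theorem, there is a step control $\bar u$ on $[0,Jh_1]$, with at most $C$ steps per cell, which has the same moments $\fm$ as $u^*$ on each of these $J$ cells. Extend $\bar u$ by zero to $\mR$, and put
$$
\tilde u(t)=\frac{1-\eta}{\eta h_1}\int_{t-\eta h_1}^t\bar u(t')\dif t'.
$$
Then $\tilde u(0)=0$ and $|\tilde u|\leq1-\eta$. On each of the $J$ cells, the moments of $\tilde u$ and $u^*$ differ by at most $C\eta h_1$. On a small cell, $\tilde u$ varies by at most $2h_2/(\eta h_1)=2n^{-5}$.

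Using one basis of selected directions in each small cell, we can choose $|r_i^*|\leq Cn^{-5}$ so that $\sum_{\tau_i\leq t}r_i^*\theta_i=\tilde u(t)$ at the end of every small cell. The unused $r_i^*$ are set to zero. Then $|u^{r^*}-\tilde u|\leq\eta$, so $u^{r^*}$ is a control.

In the small cell following $Jh_1$, choose a selected time $\tau_i$ with $|\<\Phi(u^*),\theta_i\>|\geq cM$. Apply Lemma \ref{LeCom} to $u^*$ and $u^{r^*}|_{[0,\tau_i]}$, each cut into $J$ cells and one remaining piece. We get
$$
\big|\Phi(u^*)-\Phi(u^{r^*}|_{[0,\tau_i]})\big|\leq CM\big(n^3\eta+n^6h_1/h_0\big)\leq CM/n.
$$
Thus the function $f(r):=\<\Phi(u^r|_{[0,\tau_i]}),\theta_i\>$ satisfies $|f(r^*)|\geq c\e^{-n}$.

\smallskip
(3) We return to $Q$. If $u^r$ and $u^{r'}$ are controls, then $\zeta\mapsto f(r+\zeta(r'-r))$ is holomorphic and bounded by $3$ for $|\zeta|<10$. Let $r$ be the centre of $Q$ and $r'=r^*$. The points with $\zeta\in[0,\eps/4]$ lie in $Q$. Lemma \ref{LeHol}(ii) with $k=n$ gives
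$$
\sup_Q|f|\geq\e^{-n'},\qquad n':=\lceil2nN^b\rceil.
$$
Suppose that $S=\{r\in Q:|f(r)|<3\omega\}$ fills at least half of $Q$. Use polar coordinates centred at a maximum point of $|f|$ in $Q$, as in \cite{BG}. If a ray meets $Q$ in a segment of length $\varrho$, it contributes $\varrho^m/m$ to the volume of $Q$. It contributes at most $\varrho^{m-1}$ times the length of its intersection with $S$ to the volume of $S$. Hence $S$ occupies a proportion at least $1/(2m)$ of one such segment. Lemma \ref{LeHol}(ii) with $k=n'$ now gives
$$
\e^{-n'}\leq3\omega(4\e m)^{n'}+8^{-n'}.
$$
This is impossible, because $n'\log(4\e m)\leq CN^{2-6b}\log N$ and $\omega=\exp(-N^{2-5b})$. So $|f|\geq3\omega$ on at least half of $Q$.
\end{proof}

\section{Proof of Theorem \ref{Main1}}

\subsection{An observability inequality}
Let $\|x\|\leq R$ and $X=X(x,L)$. Let $J_{t,t'}$ be the propagator of $\dot\xi=DF(X)\xi$. From now on, $m$ is the number of selected jumps in $[0,T]$. Set
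$$
G_0:=\Big\{\sup_{[0,T]}|L|\leq T^{1/4},\ m\leq\lambda\Big\}.
$$
By (\ref{Doob}) and Markov's inequality, $\mP(G_0^c)\leq CT^{1/2}$.

\begin{proposition}\label{PrObs}
There is an event $G\subset G_0$ with $\mP(G^c)\leq CT^{1/2}$ on which, for all $p\in H$,
\begin{equation}\label{Obs}
\|J_{0,T}^*p\|\leq C\omega^{-1}\max_{i\leq m}|\<J_{\tau_i,T}^*p,\theta_i\>|+\delta\|p\|.
\end{equation}
\end{proposition}

\begin{proof}
Place $\lfloor T/(2h)\rfloor$ consecutive \emph{windows} of length $h$ in $[T/2,T]$, and put $\sigma=T/2$.

\smallskip
(1) \emph{Galerkin approximation.} On a window $I=[t_0,t_0+h]$, solve
$$
\dif Y=F_K(Y)\dif t+\dif L,\quad Y_{t_0}=\Pi_KX_{t_0},\qquad\dot q=-DF_K(Y)^*q.
$$
Both equations are solved forward in time, so their solutions are adapted when $q_{t_0}$ is deterministic.

The following bounds hold as long as $|L|$ has not exceeded $T^{1/4}$. By (\ref{Gev}), $\|X_t\|_{(\sigma)}\leq C$ on $I$. In the norm $\|\cdot\|_{(\sigma)}$, the maps $F_K$ and $DF_K$ are bounded by $CK^2$ on bounded sets, and $hK^2=1/N$. Hence $\|Y_t\|_{(\sigma)}\leq C$. Also, the propagators of $\dot g=DF_K(Y)g$ between any two times in $I$ differ from the identity by $O(1/N)$, both for $\|\cdot\|$ and for $\|\cdot\|_{(\sigma)}$. In particular,
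\begin{equation}\label{qst}
\|q_t-q_{t_0}\|\leq CN^{-1}\|q_{t_0}\|.
\end{equation}
The process $Y$ solves (\ref{SDE}) with the additional force $-(1-\Pi_K)\cN(Y)$. By (\ref{Alg}), this force has norm at most $C\e^{-\sigma K}$ in $H^{s-1}$. So (\ref{Lin}) gives $\|X-Y\|\leq C\e^{-\sigma K}$ on $I$. Consequently, for $g\in H_K$,
\begin{equation}\label{Def}
\|DF(X)g-DF_K(Y)g\|_-\leq C\e^{-\sigma K}\|g\|_{(\sigma)}.
\end{equation}

\smallskip
(2) \emph{A net of covectors.} The set
$$
\mathcal Q:=\{q\in H_K:\|q\|\leq1,\ \|\Pi_Nq\|\geq1/2\}
$$
has an $\omega/2$-net with at most $(C/\omega)^{\dim H_K}\leq\exp(N^{2d+2})$ points. Fix a window and take a point of the net as $q_{t_0}$.

The window contains $\lfloor N^{2d+12}\rfloor$ consecutive intervals of length $h_0$. At the start of each of them, if $|L|$ has not yet exceeded $T^{1/4}$, the pair $(Y,q)$ satisfies (\ref{Init}) with $R_1=C$, by step (1). We apply Proposition \ref{PrSub} conditionally on the past, to the increments of the noise on each interval in turn. This gives
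$$
\mP\Big(G_0\cap\Big\{\max_{\tau_i\in I}|\<q_{\tau_i},\theta_i\>|<3\omega\Big\}\Big)\leq(3/4)^{\lfloor N^{2d+12}\rfloor}.
$$
Remove these events from $G_0$, for all windows and all net points, and call the remaining event $G$. Then $\mP(G^c)\leq CT^{1/2}$. By linearity and (\ref{qst}), on $G$ we have
\begin{equation}\label{Net}
\max_{\tau_i\in I}|\<q_{\tau_i},\theta_i\>|\geq2\omega\qquad\text{for every window $I$ and every }q_{t_0}\in\mathcal Q.
\end{equation}
The rest of the proof is deterministic, for a sample in $G$.

\smallskip
(3) \emph{Choice of the window.} Let $\|p\|=1$ and $p_t=J_{t,T}^*p$. We may assume $\|p_0\|>\delta$. Since $p_0=J_{0,t}^*p_t$, we have $\|p_0\|\leq C\|p_t\|$ for all $t$.

Put $\Lambda_t=\|\nabla p_t\|^2/\|p_t\|^2$. The adjoint equation $\dot p=-DF(X)^*p$, together with $|\<p,D\cN(X)p\>|\leq C\|p\|_+\|p\|$, gives
$$
\frac\kappa2\Lambda_t-C\leq\frac{\dif}{\dif t}\log\|p_t\|\leq2\kappa\Lambda_t+C.
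$$
Hence $\int_0^T\Lambda\leq CN^{2-4b}$. So there is a window $I=[t_0,t_0+h]$ with
$$
\int_I\Lambda\leq ChN^{2-3b}\leq hN^2/4.
$$
On this window,
\begin{equation}\label{pst}
\|p_t\|=(1+o(1))\|p_{t_0}\|,\qquad\int_I\|p_t\|_+\dif t\leq ChN\|p_{t_0}\|.
\end{equation}
At some $t\in I$ we have $\Lambda_t\leq N^2/4$, and thus $\|\Pi_Np_t\|\geq\frac{\sqrt3}2\|p_t\|$. Moreover,
$$\|\Pi_N\dot p\|\leq\kappa N^2\|p\|+C\|p\|_+.$$
By (\ref{pst}), $\Pi_Np$ therefore changes by $o(\|p_{t_0}\|)$ on $I$. It follows that $\Pi_Kp_{t_0}/\|p_{t_0}\|\in\mathcal Q$.

\smallskip
(4) \emph{Comparison.} Take $q_{t_0}=\Pi_Kp_{t_0}$. For $\tau_i\in I$, solve $\dot g=DF_K(Y)g$ backward from $g_{\tau_i}=\theta_i$. By step (1), $\|g\|_{(\sigma)}\leq C$. The product $\<q,g\>$ is constant, and $\<q_{t_0},g_{t_0}\>=\<p_{t_0},g_{t_0}\>$. By (\ref{Def}) and (\ref{pst}),
$$
|\<p_{\tau_i}-q_{\tau_i},\theta_i\>|=\Big|\int_{t_0}^{\tau_i}\<p,DF_K(Y)g-DF(X)g\>\dif t\Big|\leq C\e^{-\sigma K}\|p_{t_0}\|.
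$$
Since $\sigma K=N^{2-b}/2$, the right side is at most $\omega\|p_{t_0}\|$. With (\ref{Net}) we obtain
$$
\max_{i\leq m}|\<p_{\tau_i},\theta_i\>|\geq\omega\|p_{t_0}\|\geq c\omega\|p_0\|,
$$
which proves (\ref{Obs}).
\end{proof}

\subsection{Proof of Theorem \ref{Main1}}
Functions on $H$ are extended by zero at the cemetery point.

\begin{lemma}\label{LeStep}
Let $\|x\|\leq R$ and $\|x-x'\|\leq\delta$. For every Borel function $f$ with $|f|\leq1$,
$$
|\cP_Tf(x)-\cP_Tf(x')|\leq CT^{1/2}+\mathrm{osc},
$$
where $\mathrm{osc}$ is the supremum of $|f(y)-f(y')|$ over $\|y\|\leq\|x\|+CT^{1/4}$ and $\|y-y'\|\leq\delta^{3/2}$.
\end{lemma}

\begin{proof}
Condition on $L'$, $(\tau_i)$ and $(\theta_i)$. Write $X(x,r)$ for the solution as a function of $r\in Q=[\eps,2\eps]^m$. Partition $Q$ into equal cubes of side $\rho\in[\delta^{3/4}/2,\delta^{3/4}]$. Cubes which do not meet the section of $G$ have total probability at most $\mP(G^c)$, after averaging over the conditioning.

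Let $Q'$ be one of the other cubes, and choose $r^*\in Q'$ in the section of $G$. Let $J$ be the propagator along $X^*=X(x,r^*)$. We claim that there is $w\in\mR^m$ with
\begin{equation}\label{Ctrl}
|w|_1:=\sum_i|w_i|\leq C\omega^{-1}\delta,\qquad\Big\|J_{0,T}(x'-x)+\sum_iw_iJ_{\tau_i,T}\theta_i\Big\|\leq\delta^2.
\end{equation}
Indeed, the sum of the ball of radius $\delta^2$ and the set of all $\sum_iw_iJ_{\tau_i,T}\theta_i$ with $|w|_1\leq C\omega^{-1}\delta$ is closed, convex and symmetric. Its support function is $\delta$ times the right side of (\ref{Obs}). By the Hahn--Banach theorem, it contains $J_{0,T}(x'-x)$.

By (\ref{Par}) and $m\leq\lambda$, we have $|w|_1\leq\delta^{0.95}$ and $m\rho\leq\delta^{0.7}$. Suppose that $r$ and $r+w$ both lie in $Q'$. The corresponding forcing paths are bounded by $2T^{1/4}$. By (\ref{Lip}), both $X(x,r)$ and $X(x',r+w)$ stay within $C\delta^{0.7}$ of $X^*$. Their difference at time $T$ is exactly
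$$
\tilde J_{0,T}(x'-x)+\sum_iw_i\tilde J_{\tau_i,T}\theta_i,
$$
where $\tilde J$ is the propagator associated with (\ref{Mean}). By (\ref{Lin}), $\|\tilde J-J\|\leq C\delta^{0.7}$. Hence (\ref{Ctrl}) gives
$$
\|X_T(x',r+w)-X_T(x,r)\|\leq\delta^2+C\delta^{1.65}\leq\delta^{3/2}.
$$
Also $\|X_T(x,r)\|\leq\|x\|+CT^{1/4}$ by (\ref{Gev}).

The translation $r\mapsto r+w$ preserves Lebesgue measure. It moves out of $Q'$ a proportion at most $|w|_1/\rho\leq2\delta^{0.2}$ of that cube. So the averages of $f(X_T(x,\cdot))$ and $f(X_T(x',\cdot))$ over $Q'$ differ by at most $4\delta^{0.2}+\mathrm{osc}$. Sum over the cubes and integrate. The choices of $r^*$ and $w$ serve only to bound measurable integrals, so they need not be measurable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
We may assume that $\delta_0=\|x-x'\|$ is small. Put $\delta_j=\delta_0^{(3/2)^j}$. Let $N_j$ and $T_j$ be the parameters corresponding to $\delta_j$ in (\ref{Par}), so that
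$$T_j=(\log(1/\delta_j))^{-b/(2-4b)}.$$
This is a decreasing geometric sequence. We use Lemma \ref{LeStep} with radius $R+1$. For $\delta_0$ small enough,
$$
S_j:=\sum_{i\geq j}T_i\leq t,\qquad R_j:=R+C\sum_{i<j}T_i^{1/4}\leq R+1.
$$
Let $f$ be Lipschitz with $|f|\leq1$, and set
$$
\Delta_j=\sup\big\{|\cP_{S_j}f(y)-\cP_{S_j}f(y')|:\ \|y\|\leq R_j,\ \|y-y'\|\leq\delta_j\big\}.
$$
The Markov property and Lemma \ref{LeStep} give $\Delta_j\leq CT_j^{1/2}+\Delta_{j+1}$. By (\ref{Lip}) and (\ref{Doob}),
$$\Delta_j\leq CS_j+C\,\mathrm{Lip}(f)\,\delta_j\longrightarrow0.$$
Consequently
$$
|\cP_{S_0}f(x)-\cP_{S_0}f(x')|\leq CT_0^{1/2}\leq C(\log(1/\delta_0))^{-b/4},
$$
with $C$ independent of $f$. Bounded Lipschitz functions determine the total variation on $H$, and the masses of the cemetery point are determined by those of $H$. This proves (\ref{TVest}) at time $S_0$. The total variation distance does not increase with time, and $S_0\leq t$.
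\end{proof}

\section{Proof of Theorem \ref{Main2}}

The idea is that, at a given resolution, the initial condition carries more information than the noise. Let $\Omega_t=\{\sup_{[0,t]}|L|\leq1\}$. We take $t$ so small that Lemma \ref{LeLoc} applies with $R=1$ and $\mP(\Omega_t)\geq7/8$. The constants below do not depend on $t$.

\subsection{A backward estimate}
We use the logarithmic convexity argument of Bardos and Tartar \cite{BT}.

\begin{lemma}\label{LeBack}
On $\Omega_t$, for all $N\geq1$ and all $x,x'$ in the unit ball of $H_N$,
$$
\|X_t(x)-X_t(x')\|\geq c\,\e^{-C_1tN^2}\|x-x'\|.
$$
\end{lemma}

\begin{proof}
The difference $\xi$ satisfies $\dot\xi=\kappa\Delta\xi+g$. By (\ref{Alg}) and (\ref{Gev}),
$$\|g\|\leq\phi\|\xi\|_+,\qquad\phi=C(1+\|X(x)\|_++\|X(x')\|_+),\qquad\int_0^t\phi^2\leq C.$$
While $\xi\neq0$, put $\Lambda=\|\xi\|_+^2/\|\xi\|^2$ and $\psi=(1-\Delta-\Lambda)\xi$. Then
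$$
\tfrac12\|\xi\|^2\dot\Lambda=-\kappa\|\psi\|^2+\<g,\psi\>\leq\frac{\phi^2}{4\kappa}\|\xi\|_+^2.
$$
So $\Lambda\leq CN^2$. It remains to integrate
$$\frac{\dif}{\dif t}\log\|\xi\|\geq-\kappa\Lambda-\phi\sqrt\Lambda\geq-2\kappa\Lambda-\frac{\phi^2}{4\kappa}.$$
The resulting bound also shows that $\xi$ does not vanish.
\end{proof}

\subsection{Proof of Theorem \ref{Main2}}
By (\ref{Few}), $L$ is a linear drift plus the sum of its jumps. Let $j$ be a large integer. The jumps of size at most $\e^{-2j}$ have expected total size at most $Cj^{d/2}\e^{-2j}$. The larger jumps in $[0,t]$ have expected number at most $Ctj^{d/2}$. By Markov's inequality, there is a subset of $\Omega_t$ of probability at least $3/4$ on which the former have total size at most $\e^{-3j/2}$ and the latter number at most $Ctj^{d/2}$.

On this subset, record each larger jump with accuracy $\e^{-2j}$ and its time with accuracy $\e^{-4j}$. There are at most $\exp(Ctj^{1+d/2})$ possible records. Two paths with the same record differ by $o(\e^{-j})$, both in $L^2(0,t)$ and at time $t$. By (\ref{Lip}), there is therefore a union $\Gamma_j$ of at most $\exp(C_2tj^{1+d/2})$ balls of radius $\e^{-j}$ such that
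$$
\cP_t(0,\Gamma_j)\geq3/4.
$$

Fix $\rho\in(0,1)$ and let $N^2=j/(4C_1t)$. For large $j$, the ball of radius $\rho$ in $H_N$ contains a finite $\e^{-j/4}$-separated set $\mathcal W$ with
$$
\#\mathcal W\geq(\rho\e^{j/4})^{\dim H_N}\geq\exp(c_1t^{-d/2}j^{1+d/2}),
$$
where $c_1$ does not depend on $\rho$. By Lemma \ref{LeBack}, on $\Omega_t$ the points $X_t(x)$, $x\in\mathcal W$, are $c\e^{-j/2}$-separated. So each ball of $\Gamma_j$ contains at most one of them.

If $t$ is so small that $c_1t^{-d/2}>2C_2t$, it follows that
$$
\frac1{\#\mathcal W}\sum_{x\in\mathcal W}\cP_t(x,\Gamma_j)\leq\frac18+o(1),\qquad j\to\infty.
$$
Thus, for every $\rho$, some $x$ with $\|x\|\leq\rho$ satisfies $\|\cP_t(x,\cdot)-\cP_t(0,\cdot)\|_\TV\geq1/2$. The product of two strong Feller kernels on a Polish space is continuous in total variation; see \cite[Section 3.2]{HM}. Hence $\cP_{t/2}$ is not strong Feller.\qed

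\section{Proof of Theorem \ref{Main3}}

By Lemma \ref{LeNS}, Theorem \ref{Main1} applies with $a$ close to $1$. We also use the classical global existence and smoothing for the 2D Navier--Stokes equation (see \cite[Chapter 2]{KS}), applied to $v=X-\ell$. They give
\begin{equation}\label{Smo}
\|X_1(x,\ell)\|_+\leq C(R)\qquad\text{if }|x|_0+\sup_{[0,1]}|\ell|\leq R.
\end{equation}

\subsection{Overlap of transition probabilities}

\begin{lemma}\label{LeOv}
For each $R$ there are an integer $k$ and $\gamma>0$ such that
$$\|\cP_k(x,\cdot)-\cP_k(x',\cdot)\|_\TV\leq1-\gamma\qquad\text{whenever }|x|_0,|x'|_0\leq R.$$
\end{lemma}

\begin{proof}
We first show that $\mP(\sup_{[0,1]}|L|\leq C\epsilon)>0$ for every $\epsilon\in(0,r_0)$. Write
$$L_t=te+L^1_t+L^2_t,$$
where $L^2$ is the sum of the jumps larger than some $\epsilon'<\epsilon$, and $L^1$ consists of the Gaussian part and the compensated remaining jumps. For small $\epsilon'$, the event $\sup_{[0,1]}|L^1|\leq\epsilon$ has positive probability.

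By the assumption on $\chi$, the vector $-e$ is a nonnegative combination of at most $\dim E$ vectors $\theta\in\mathrm{supp}\,\chi$. So $t\mapsto-te$ is within $C\epsilon$ of a step path whose jumps $\epsilon\theta$ belong to the support of the L\'evy measure of $L^2$. With positive probability, $L^2$ has the same number of jumps, with nearly the same times and sizes. The claim follows by independence.

If $|\ell|\leq\epsilon\leq1$ on $[0,1]$, the energy identity for $v=X-\ell$ gives
$$\frac{\dif}{\dif t}|v|_0\leq-\kappa|v|_0+C\epsilon(1+|v|_0).$$
For small $\epsilon$, it follows that $|X_1|_0\leq\e^{-\kappa/2}|x|_0+C\epsilon$. Iterate this bound, and then use (\ref{Smo}) and interpolation between $L^2$ and $H^{s+1}$. For any $\rho>0$ we obtain an integer $k$ and an event of probability $2\gamma>0$ on which $\|X_{k-1}(x)\|\leq\rho$ for all $|x|_0\leq R$.

By Theorem \ref{Main1}, we can choose $\rho$ so that $\|\cP_1(y,\cdot)-\cP_1(y',\cdot)\|_\TV\leq1/2$ for $\|y\|,\|y'\|\leq\rho$. The lemma follows from the Markov property.
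\end{proof}

\subsection{Proof of Theorem \ref{Main3}}
Let $V(x)=(1+|x|_0^2)^{1/2}$. Its first two derivatives on $L^2$ are bounded. The nonlinearity preserves the energy, so
$$DV(x)F(x)=-\kappa|\nabla x|_0^2/V(x)\leq-\kappa V(x)+\kappa.$$
By It\^o's formula, for integers $j\geq0$ and $t\in[0,1]$,
\begin{equation}\label{Lya}
V(X_{j+t})\leq\e^{-\kappa t}V(X_j)+C(1+\Gamma_j+M_j).
\end{equation}
Here $\Gamma_j$ is the sum of the $|\Delta L|$ exceeding $1$ on $(j,j+1]$. The variable $M_j$ is the supremum of the modulus of the martingale increments on this interval, where the martingale comes from the Gaussian part and the small jumps. Doob's inequality gives $\mE M_j\leq C$, uniformly in $j$ and $x$.

(i) The $\Gamma_j$ are independent and identically distributed, with $\mE\log(1+\Gamma_0)<\infty$. Hence $\sum_j\e^{-\kappa j}\Gamma_j<\infty$ almost surely. Iterating (\ref{Lya}), we see that $V(X_j)\leq\e^{-\kappa j}V(x)+\Xi_j$, where the laws of the $\Xi_j$ are tight uniformly in $j$ and $x$.

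This has two consequences. First, by (\ref{Smo}) the laws $\cP_j(0,\cdot)$ are tight in $H$, so the Feller kernel $\cP_1$ has an invariant probability measure $\mu$. Second, there is $R$ such that, for every $x$, we have $\mP(|X_j(x)|_0\leq R)\geq1/2$ for all large $j$. Set
$$
\Theta=\sup_{x,x'}\lim_{t\to\infty}\|\cP_t(x,\cdot)-\cP_t(x',\cdot)\|_\TV.
$$
For any $x,x'$ and large $j$, Lemma \ref{LeOv} shows that $\cP_{j+k}(x,\cdot)$ and $\cP_{j+k}(x',\cdot)$ have a common part of mass at least $\gamma/2$. The Markov property and dominated convergence give $\Theta\leq(1-\gamma/2)\Theta$. So $\Theta=0$.

In particular, $\mu$ is the only invariant probability measure of $\cP_1$. Since $\mu\cP_t$ is another one, $\mu\cP_t=\mu$ for all $t$. Integrating over $x'$ with respect to $\mu$ gives the asserted convergence.

(ii) Now $\mE\Gamma_0^p<\infty$. By (\ref{Lya}) and the subadditivity of $y\mapsto y^p$,
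$$
\cP_tV^p\leq\e^{-p\kappa t}V^p+C,\qquad t\geq0.
$$
We use Harris' theorem in the form given in \cite[Section 1]{HMS}. If $U\geq0$ satisfies $\cP_tU\leq C\e^{-ct}U+C$, and on each sublevel set of $U$ the transition probabilities at some time are at total variation distance at most $1-\gamma<1$, then $\|\cP_t(x,\cdot)-\mu\|_\TV\leq C\e^{-ct}(1+U(x))$ with new constants. By Lemma \ref{LeOv}, this applies to $U=V^p$.\qed

\end{document}
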